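# Parity noise and the interface limit of sandpile dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Manna sandpile is mapped exactly to an interface whose quenched noise is independent from site to site and exponentially correlated in the height. This noise is the parity of the number of grains. For a ring of $L$ sites with jumps of range $L^{3/4}$, started in its stationary state, we prove that the toppling field converges to the continuum quenched Edwards–Wilkinson equation with Ornstein–Uhlenbeck disorder. A depinning automaton with point disorder has the same limit. The noise from random redistribution and the noise from postponed topplings both vanish. In every dimension, a Manna model on weakly coupled large cells converges to the lattice version of the equation.

---

Sandpile automata are the standard examples of self-organized criticality [1]. Slow addition of grains and fast relaxation bring them to a stationary state with avalanches of all sizes. The usual stochastic example is the Manna model [2], in Dhar's Abelian form [3].

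Avalanches also occur when an elastic interface is pulled through a random medium, as described by the quenched Edwards–Wilkinson equation or linear interface model (LIM) [4]. In rice-pile models the random thresholds supply such a medium directly [5]. In the Manna model the randomness lies instead in the motion of the grains. Alava and Lauritsen [6] wrote it as a discrete LIM with two extra terms: $\tau$, from the random redistribution, and $\sigma$, from the restriction to one toppling per step. Both are read off from the run itself. They conjectured that the model is in the point-disorder LIM class, and asked whether $\sigma$ can change the class.

The closest later result is that of Le Doussal and Wiese [7]. They mapped the field equations of conserved directed percolation to a LIM with Ornstein–Uhlenbeck disorder, and noted that the description of the Manna model by these equations is unproven. Wiese [8] obtained the equations by a non-rigorous coarse-graining of a Manna model with long jumps. Rigorous work on this model and on activated random walk includes results on densities [9], complete graphs [10,11], and a law of large numbers on coupled cliques [12]. To our knowledge, no interface limit has been proved.

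In this Letter we derive the LIM from the Manna toppling rules. We first identify a quenched medium whose law is known before the run. We then prove convergence of the stationary state and of the driven dynamics, together with existence and uniqueness for the limit equation. This establishes the conjecture of [6] in the sense of weak universality, where the jump range grows with the system, as for the long-range contact process [13]. The nearest-neighbor case remains open.

The models are the following. Place $L$ equally spaced sites on $\mathbb T=\mathbb R/\mathbb Z$. Fix $m>0$ and a smooth, even, compactly supported probability density $P$ that is non-increasing on $[0,\infty)$. Put
$$\varepsilon=L^{-1/4},\qquad R=\varepsilon L,\qquad \mu=m^2\varepsilon^2,\qquad D=\tfrac12\int x^2P(x)\,dx .$$
Let $q(x)$ be proportional to $P(x/\varepsilon)$, with $\sum_xq(x)=1-\mu$. A time step lasts $\varepsilon^2$, and all times are rounded to this grid.

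In the *Manna model*, every site with $z(x)\ge2$ topples once per step and emits two grains. Each grain independently moves to $x'$ with probability $q(x'-x)$ or is lost with probability $\mu$. Let $H(x,t)$ count the topplings before time $t$, and put $V=2H$. The drive adds independent Poisson numbers of grains, with mean $\Phi(x,t)$ up to time $t$. Let $\pi_L$ be the stationary law when single grains are added at uniform sites, with full relaxation in between.

For comparison we use the standard *narrow-well automaton* for the point-disorder LIM; see [14]. Above each site lies an independent Poisson process of wells, of density $2$. In each step the height $V(x)$ moves to the first well at or above $Y(x)$, where $Y=\varepsilon^2f+q*(V-\frac12)$ and $f$ is the applied force.

The mapping of the Manna model starts from the field $Y=\Phi+q*V$. As in [6], let $\tau$ be the number of arrivals minus $Y$; here it includes the shot noise of the drive. We generate the arrivals by the soft local times of Popov and Teixeira [15]. Attach independent unit-rate Poisson processes $N_x$ to the sites and to the sink, each with a level $y(x)$ that starts at zero.

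When a grain leaves $x$, raise every $y(x')$ at speed $q(x'-x)$, and the level of the sink at speed $\mu$. Stop when a Poisson point is met, and send the grain there. The destination has the required law. The elapsed time is a unit exponential variable, independent of the destination and of the past, and the processes above the new levels are fresh. The drive is realized by raising $y$ by the increments of $\Phi$. The number of arrivals at $x$ is then $N_x(y(x,t))$, with
$$y=Y+e,\qquad e=q*(U-V),\tag{1}$$
where $U(x,t)$ is the sum of the exponential times of the grains emitted from $x$.

Take independent fair bits $z_0(x)$ as the initial state. Topplings preserve parity, so $z\bmod2=\frac12-\eta(x,y(x,t))$, where
$$\eta(x,h)=\tfrac12(-1)^{z_0(x)+N_x(h)},\qquad \langle\eta(x,h)\eta(x',h')\rangle=\tfrac14\delta_{xx'}e^{-2|h-h'|}.\tag{2}$$
We extend $\eta$ stationarily to $h<0$ and write $\eta(v)$ for $x\mapsto\eta(x,v(x))$. In one step a site emits $z-(z\bmod2)-\sigma$ grains, where $\sigma=2(\lfloor z/2\rfloor-1)_+$ counts the grains whose toppling is postponed. Since $z=z_0+Y+\tau-V$, we obtain exactly
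$$Y(t+\varepsilon^2)=\Phi(t+\varepsilon^2)+q*\big[Y+\eta(y)-\eta(0)+\tau-\sigma\big](t).\tag{3}$$
This construction works for any jump law on any finite graph. At a toppling, the $\sigma$-noise of [6] equals $-\sigma-(z\bmod2)$. We have moved its parity part into $\eta$.

The well automaton obeys $Y(t+\varepsilon^2)=\varepsilon^2f+q*[Y+\eta(Y)](t)$, where now $\eta(x,h)+\frac12$ is the distance from $h$ to the next well. That distance is exponential with rate $2$, and lack of memory shows that $\eta$ again has the covariance (2).

The common limit will be
$$\partial_tu=D\,\partial_x^2u-m^2u+f+\xi(x,u),\qquad \langle\xi(x,h)\xi(x',h')\rangle=\tfrac14\delta(x-x')e^{-2|h-h'|}.\tag{4}$$
To give it a meaning, fix $\alpha=11/10$. Write $\|v\|_\alpha=\|v\|_\infty+[v']$, where $[v']$ is the Hölder seminorm of $v'$ of order $\alpha-1$. For $v\in C^\alpha(\mathbb T)$ and arcs $I$, the integral $\int_I\xi(x,v(x))dx$ stands for the centered Gaussian field $\Xi(v;I)$ with covariance
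$$\tfrac14\int_{I\cap\tilde I}e^{-2|v-\tilde v|}\,dx .$$
Lemma 1 constructs it for all $v$ at once. A *solution* is a continuous function, locally bounded in time in $C^\alpha$, that satisfies (4) as a distribution. A *pinned state* is a time-independent solution.

**Theorem 1.** *Let $f\ge0$ be continuous on $\mathbb T\times[0,\infty)$, non-decreasing in $t$, and bounded in $C^2(\mathbb T)$.*

*(i) For each constant force $w$, Eq. (4) almost surely has a least pinned state $u^*_w$. It almost surely has exactly one solution $u$ with force $f$ and $u(0)=u^*_0$.*

*(ii) Start the Manna model from $\pi_L$ and take $\Phi=\varepsilon^2f$ for $t>0$. Then, jointly in law and uniformly in $x$, in $I$ and in bounded $t$,*
$$2q*H(t)\to u(t)-u^*_0,\qquad L^{-1/2}\sum_{x\in I}\big(z(x,0)-\tfrac12\big)\to-\Xi(u^*_0;I).\tag{5}$$
*If $f$ equals a constant $w$ for large $t$, then also $2q*H(\infty)\to u^*_w-u^*_0$.*

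*(iii) The well automaton, started from its least fixed point at zero force, has the same limits. Here $V(t)-V(0)$ replaces $2H$, and $Y-V+1$ replaces $z$.*

Since $D$ and $m$ are arbitrary, the limits include interfaces that are arbitrarily many Larkin lengths long.

For higher dimensions we use cells, called villages in [12]. Let $\Lambda\subset\mathbb Z^d$ be finite and replace each of its points by a cell of $L$ sites. An emitted grain moves to each neighboring cell with probability $\nu L^{-1/2}$, where $\nu>0$, and otherwise stays in its own cell. It lands on a uniform site of the chosen cell, and is lost if it leaves $\Lambda$.

**Theorem 2.** *For every $d$, parts (i) and (ii) of Theorem 1 hold for this model, with cells in place of arcs and with limit equation*
$$\dot u_x=\nu\nabla^2u_x+f_x+\xi_x(u_x),\qquad u=0\text{ outside }\Lambda .$$
*The $\xi_x$ are independent stationary Ornstein–Uhlenbeck processes with covariance $\frac14e^{-2|h-h'|}$.*

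We now study the terms of (3), beginning with $\eta$. Constants $C,c$ do not depend on $L$, and "w.h.p." means with probability tending to one. On the ring put $\nabla v(x)=L[v(x+1/L)-v(x)]$. We identify a lattice function with its piecewise cubic Hermite interpolation with slopes $\nabla v$, whose $C^\alpha$ norm is comparable to the discrete one. Forces are measured by
$$g(I)=L^{-1/2}\sum_{x\in I}g(x),\qquad \|g\|_*=\sup_I\frac{|g(I)|}{(|I|\vee\varepsilon)^{\gamma}},\qquad\gamma=\tfrac18 .$$
Put $\Xi_L(v;I)=\eta(v)(I)$ and $B_K=\{v:[v']\le K,\ \|v\|_\infty\le K^4\}$.

In both models the columns $\eta(x,\cdot)$ are independent, identically distributed, stationary and centered, with $\langle|\eta|^k\rangle\le C^kk!$. Their oscillation over a window of length $a\le1$ has $k$-th moment at most $C^kk!\,a$. Indeed, it exceeds $a$ only if the window contains a Poisson point, and it then has an exponential tail.

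**Lemma 1.** *There is a tight sequence of random variables $Z=Z_L$ such that, for $1\le K\le L$ and $v,\tilde v\in B_K$,*
$$\|\eta(v)\|_*\le ZK^{2/3},\qquad |\Xi_L(v;J)-\Xi_L(\tilde v;J)|\le ZK^{2/3}r^{41/40}.\tag{6}$$
*Here $J$ is any dyadic arc of length $r\ge\varepsilon$ on which $|v-\tilde v|\le Kr^\alpha$. Moreover, $\Xi_L\to\Xi$ in law, uniformly over arcs and over each $B_K$. The limit is continuous there for the sup norm. Almost surely there is $Z_\infty<\infty$ such that, for all $K\ge1$, all $v,\tilde v\in B_K$ and all arcs,*
$$|\Xi(v;I)-\Xi(\tilde v;I)|\le Z_\infty\Big(K|I|^\alpha+\sup_I|v-\tilde v|\Big)^{2/3}|I|^{7/24}.\tag{7}$$

*Proof.* We use chaining, as for empirical processes [16]. It suffices to take $K$ dyadic. Let $r_K$ be the least dyadic $r$ with $LKr^{1+\alpha}\ge1$. For large $L$ we have $1/L<r_K<\varepsilon$.

On a dyadic arc $J$ of length $r\ge r_K$, consider the affine functions with endpoint values in $r^\alpha\mathbb Z\cap[-K^4-1,K^4+1]$. Every $v\in B_K$ is within $2Kr^\alpha$ on $J$ of one of them, which we call $\ell_Jv$.

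Put $\lambda=Z\log(2K/r)$. We require three bounds for all these affine functions $\ell$.

- We have $|\Xi_L(\ell;J)|\le\lambda r^{1/2}$. For $r=r_K$ this also holds on every sub-arc of $J$.
- We have $|\Xi_L(\ell;J)-\Xi_L(\ell';J)|\le\lambda K^{1/2}r^{(1+\alpha)/2}$ whenever $\ell'$ belongs to $J$ or its parent and $|\ell-\ell'|\le10Kr^\alpha$ on $J$.
- For $r=r_K$, the oscillations of $\eta(x,\cdot)$ on $\ell(x)+[-2Kr^\alpha,2Kr^\alpha]$, summed over $x\in J$ and divided by $\sqrt L$, are at most $\lambda K^{1/2}r^{(1+\alpha)/2}$.

For large $Z$, Bernstein's inequality and $LKr^{1+\alpha}\ge1$ show that each bound fails with probability at most $2e^{-c\lambda}$. For given $K,r$ there are at most $(CK/r)^C$ bounds. Summing over $K$ and $r$, the least admissible $Z$ has an exponential tail, uniformly in $L$.

Now refine $J$ down to scale $r_K$. Since $(1+\alpha)/2=21/20$, summing over dyadic $s$ gives
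$$|\Xi_L(v;J)-\Xi_L(\ell_Jv;J)|\le CZK^{1/2}\sum_{s\le r}\frac rs\,s^{21/20}\log\frac{2K}s\le CZK^{2/3}r^{41/40}.$$
After enlarging $Z$, this gives the second bound in (6). Any arc consists of at most four dyadic arcs of each length $r\ge r_K$, and two pieces of arcs of length $r_K$. Adding their contributions gives the first bound.

If $\|v-\tilde v\|_\infty\le Kr^\alpha$ with $r\ge\varepsilon$ dyadic, cut $I$ into dyadic arcs of length $r$ and two remainders. Then (6) gives
$$|\Xi_L(v;I)-\Xi_L(\tilde v;I)|\le CZK^{2/3}r^{1/40}.$$
The first bound in (6) controls changes of $I$. Thus $\Xi_L$ is asymptotically equicontinuous, and $B_K$ is compact in the sup norm. The finite-dimensional laws converge by Lindeberg's theorem, so $\Xi_L\to\Xi$.

The limit inherits (6) with $\varepsilon=0$. Apply it with $K$ replaced by $K+r^{-\alpha}\sup_J|v-\tilde v|$. As $41/40-2\alpha/3=7/24$, this is (7) for dyadic arcs. A geometric sum extends it to all arcs. ∎

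The elastic term smooths this force. Let $q_k$ be the $k$-fold convolution of $q$.

**Lemma 2.** *For $k\ge1$ and $s=k\varepsilon^2$,*
$$\|q_k*g\|_\alpha\le C\varepsilon^2e^{-m^2s}(s\wedge1)^{-79/80}\,\|g\|_*.\tag{8}$$
*If $W(t+\varepsilon^2)=\varepsilon^2f+q*[W+g](t)$ with $\|W\|_\alpha,\|g\|_*,\|f\|_\infty\le M$, then*
$$\|W(t+s)-W(t)\|_\infty\le CMs^{\alpha/2}\qquad(s\le1).\tag{9}$$

*Proof.* On the infinite lattice $q_k$ is symmetric and unimodal. The Kolmogorov–Rogozin inequality bounds by $C/\sqrt k$ the probability that the walk lies in a given interval of $O(R)$ sites after $k-1$ steps. The last step then gives $q_k(0)\le C(1-\mu)^k/(R\sqrt k)$.

By unimodality, $\|\nabla q_k\|_{\ell^1}=2Lq_k(0)\le Ce^{-m^2s}s^{-1/2}$. Splitting $q_k$ into three factors, or using the smoothness of $P$ when $k\le2$, gives
$$\|\nabla^jq_k\|_{\ell^1}\le Ce^{-m^2s}s^{-j/2}\qquad(j\le3).$$
Wrapping onto the ring does not increase these norms.

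Put $r=\sqrt s\wedge1$. Averaging over blocks of length comparable to $r$ gives $\sqrt L\,g=g_1+\nabla g_2$, with $|g_1|\le Cr^{\gamma-1}\|g\|_*$ and $|g_2|\le Cr^\gamma\|g\|_*$. Hence
$$\|\nabla^jq_k*g\|_\infty\le C\varepsilon^2e^{-m^2s}r^{\gamma-1-j}\|g\|_*\qquad(j\le2).$$
Interpolation gives (8). Symmetry of $q$ gives $\|q_k*W-W\|_\infty\le CMs^{\alpha/2}$. The bound with $j=0$ sums over the steps to $CMs^{(1+\gamma)/2}$, and $f$ contributes at most $Ms$. This proves (9). ∎

The same argument with the heat kernel gives (9) for solutions of (4).

Next come the terms $\tau$ and $e$. The first is small because redistribution almost conserves the grains.

**Lemma 3.** *Let $t_0$ and $A\ge1$ be deterministic, and suppose that $\Phi$ increases by at most $C\varepsilon^2A$ after $t_0$. Then w.h.p., at all $t\ge t_0$ with $\|Y(t)-Y(t_0)\|_\infty\le A$,*
$$\|\tau(t)-\tau(t_0)\|_*+\|e(t)-e(t_0)\|_\alpha\le C\varepsilon^{3/8}\sqrt A\log L,$$
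$$\|e(t)-e(t_0)\|_\infty\le C\varepsilon^{3/2}\sqrt A\log L .$$

*Proof.* We have $q\ge c/R$ within distance $c\varepsilon$ of zero. So between $t_0$ and such a time $t$, at most $CRA$ grains are emitted from any arc of length $O(\varepsilon)$, and at most $CLA$ in total.

Process the grains one by one. Then $\sum_{x\in I}\tau(x)$ is a martingale. A grain contributes variance at most $\mu$ unless it starts within $C\varepsilon$ of an end of $I$. Including the drive, the predictable variance is at most $C(R+\varepsilon^2L)A\le CRA$. Likewise, $R\varepsilon^j\nabla^je(x)$ is a martingale with predictable variance at most $CRA$, for $j\le2$.

All increments are centered Bernoulli, Poisson or exponential variables with bounded weights. By the martingale Bernstein inequality, the probability of ever exceeding $b$ in modulus while the predictable variance is at most $v$ is at most $2e^{-cb^2/(v+b)}$. Take $b=\sqrt{RA}\log L$ and sum over arcs and sites. The increments then satisfy
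$$|\tau(I)|\le\varepsilon^{1/2}\sqrt A\log L,\qquad|\nabla^je|\le\varepsilon^{3/2-j}\sqrt A\log L.$$
The claims follow, since $\frac12-\gamma=\frac38$ and $\frac32-\alpha>\frac38$. ∎

To reach the stationary state we use a variant of the exact sampling of Campailla and Forien [10].

**Lemma 4.** *Start from any stable state, add a Poisson number of grains of mean $\lambda$ at each site, and relax. The resulting law is within $Le^{-\lambda}$ of $\pi_L$ in total variation.*

*Proof.* Let $\hat a_x$ be the Markov operator that adds a grain at $x$ and relaxes. These operators commute, and $\hat a_x^2=\hat b_x^2$ with $\hat b_x=\mu+\sum_{x'}q(x'-x)\hat a_{x'}$ [3].

Put $\Pi=\prod_x\frac12(\hat a_x+\hat b_x)$. Then $(\hat a_x-\hat b_x)\Pi=0$. So $d_x=(\hat a_x-1)\Pi$ satisfies $d=q*d$, which forces $d=0$. Every stable state is obtained from the empty one by additions. Hence $\Pi$ sends every law to one law, which all the $\hat a_x$ preserve.

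The Poisson drive can be split into independent Poisson($\lambda$) numbers of the factors $\frac12(\hat a_x+\hat b_x)$, together with further additions. It therefore contains $\Pi$ except with probability at most $Le^{-\lambda}$. Letting $\lambda\to\infty$ shows that the stationary law is unique and equals the image of $\Pi$. ∎

The last tool is a strict form of Middleton's no-passing rule [17]. It needs a proof because $\xi$ is not a function.

**Lemma 5.** *Let $u\le\tilde u$ solve (4) on a time interval ending at $t_0$, with the same $\Xi$ and with bounded measurable forces satisfying $\tilde f\ge f+\delta$, where $\delta>0$. Then $u(t_0)<\tilde u(t_0)$ everywhere.*

*Proof.* Suppose that $\Delta=\tilde u-u$ vanishes at $(x_0,t_0)$. Its space derivative vanishes there too. With (9), this gives
$$\Delta(x,t_0-s)\le C(|x-x_0|+\sqrt s)^\alpha .$$
Let $g_s$ be the difference of the random forces at time $t_0-s$. By (7), its integral over $[x_0-r,x_0+r]$ is $O((r+\sqrt s)^{41/40})$.

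Let $G_s$ be the heat kernel of $D\partial_x^2$. Integration by parts gives
$$|G_s*g_s(x_0)|\le C\int_0^\infty|G_s'(r)|(r+\sqrt s)^{41/40}dr\le Cs^{1/80}.$$
Since $\Delta\ge0$, Duhamel's formula yields
$$0=\Delta(x_0,t_0)\ge\int_0^{s_0}e^{-m^2s}\big(\delta-Cs^{1/80}\big)\,ds .$$
The right side is positive for small $s_0$, a contradiction. ∎

*Proof of Theorem 1.* We prepare the stationary state and drive it in a single run. Start from fair bits at time $-T_0$, where $T_0=2\mu^{-1}\log L$, and take $\Phi=\mu(T_0+t\wedge0)$. During the preparation, let every site emit all its pairs at once, so that $\sigma=0$.

Let $t_*$ be the first time $t\ge0$ at which the state is stable. By the Abelian property and Lemma 4, $z(t_*)$ has law $\pi_L$ up to an error $o(1)$. After $t_*$, return to one toppling per step and take $\Phi=\mu T_0+\varepsilon^2f(x,t-t_*)$.

We begin with a crude bound. Put $K_0=\varepsilon^{-5/8}\log^2L$. Then w.h.p.
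$$\|Y(t)-T_0-t\wedge0\|_\alpha+\|e(t)\|_\alpha\le K_0\qquad(t\le t_*).\tag{10}$$
To see this, assume it before time $t$ and iterate (3) from the start. The drive contributes $T_0+t\wedge0+O(1)$. At earlier times $y\in B_{K_0}$, so $\|\eta(y)-\eta(0)\|_*\le2ZK_0^{2/3}$. Lemma 3 with $A=2T_0$ gives $\|\tau\|_*=o(K_0)$. The weights in (8) have bounded sum, so the first term of (10) is $o(K_0)$ at time $t$. Lemma 3 then gives the same for $e(t)$.

Most of the noise $\tau$ accumulated so far is a static force, which we remove by a tilt. Put $T=\varepsilon^{-2/3}$, so that $K_0=o(T)$. Define
$$\psi=T_0+e(-T)+\sum_{k\ge1}q_k*[\tau(-T)-\eta(0)],$$
$$u_L=y-\psi,\qquad W=u_L-e+e(-T).$$
The profile $\psi$ is known at time $-T$, and $\|\psi-T_0\|_\alpha\le K_0$ w.h.p.

Given the run up to $-T$, the columns above $y(-T)$ are independent two-state chains flipping at rate one. Couple each to a stationary chain. All pairs have merged after a height $\log L$, except with probability at most $Le^{-2\log L}$. By (10), $y(t)-y(-T)\ge\log L$ for $t\ge-T/2$. Shifting stationary columns by known amounts preserves their law. Thus there is a field $\tilde\eta$, with the same law as $\eta$, such that w.h.p. $\eta(y)=\tilde\eta(u_L)$ for $t\ge-T/2$.

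From now on $\Xi_L$ and $Z$ refer to $\tilde\eta$. Equation (3) becomes
$$W(t+\varepsilon^2)=\varepsilon^2f_L(t+\varepsilon^2)+q*\big[W+\tilde\eta(u_L)+E\big](t),\tag{11}$$
where $E=\tau-\tau(-T)-\sigma$. The force is $f_L=m^2(t\wedge0)$ up to $t_*$, and $f_L=f(x,t-t_*)$ afterwards.

Put $\omega(t)=1+|t\wedge0|$ and $K=C(1+Z)^3$ with $C$ large. We claim that w.h.p., for all $t\ge-T/2$,
$$1+\|u_L(t)\|_\alpha\le K\omega(t),\qquad \|E(t)\|_*+\|u_L(t)-W(t)\|_\alpha\le\varepsilon^{1/25}.\tag{12}$$
Assume this before time $t$. Iterate (11) from time $-T/2$, when $\|W+T/2\|_\alpha\le T$ by (10). Using (6), (8) and $\omega(t-s)\le(1+s)\omega(t)$, we get
$$\|W(t)-t\wedge0\|_\alpha\le C+CTe^{-m^2(t+T/2)}+CZ\big(K\omega(t)\big)^{2/3}.\tag{13}$$
The middle term is at most $C\omega(t)$, and at most $C$ for $t\ge-T/4$.

By (10) up to $t_*$, and by (13) afterwards, $\|Y(t)-Y(-T)\|_\infty\le2T$. Lemma 3 therefore bounds the increments of $\tau$ and $e$ by $C\varepsilon^{1/24}\log L$. This proves (12) at time $t$, apart from the contribution of $\sigma$.

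The velocity constraint acts only after $t_*$. We use (9) and the sup bound of Lemma 3, which is now $C\varepsilon^{7/6}\log L$. Since $K$ is tight, they show that w.h.p. each step between $t_*$ and $t$ raises $y$ by at most $a=\varepsilon^\alpha\log L$. Moreover, $y(x)$ stays in the window $\psi(x)+[-\log L,\log L]$.

A site that starts stable and receives at most two grains per step always has $z\le3$, and hence $\sigma=0$. So $\sigma(x)\ne0$ requires three points of $N_x$ in the window, within distance $a$ of each other. In that case $\sigma(x)$ is at most the number of points in the window.

The windows lie above $y(-T)$, so their points are Poisson given the run up to $-T$. The expected number of points in windows that contain such a triple is at most $CLa^2\log^2L$. By Markov's inequality, on one event of high probability that does not depend on $t$,
$$\|\sigma\|_*\le L^{1/2}\varepsilon^{-\gamma}a^2\log^3L=\varepsilon^{3/40}\log^5L.\tag{14}$$
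This completes the proof of (12).

We now pass to the limit. By Lemma 1 and the almost sure representation theorem [16], every sequence of sizes has a subsequence along which we may assume the following almost surely: $\Xi_L\to\Xi$, the variables $Z$ are bounded, and (11)–(13) hold for large $L$.

By (9) and (12), time translates of $u_L$ to times bounded below are precompact for local uniform convergence. Every limit solves (4), with a weak-$*$ limit of the translated $f_L$ as its force. To check this, test (11) against a smooth function $\varphi$. We have
$$\varepsilon^{-2}(q*\varphi-\varphi)\to D\varphi''-m^2\varphi .$$
After summation by parts, the noise term converges by Lemma 1, and $E$ disappears by (12). At a stable state, (11) holds with $W$ and the force frozen. Hence every limit point $u^\circ$ of $u_L(t_*)$ is pinned at force zero.

To identify $u^\circ$, let $\tilde u$ be any pinned state at a force $\delta>0$. We claim that, for large $L$,
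$$u_L(t)<\tilde u\qquad(-T/4\le t\le t_*).\tag{15}$$
By (13), this holds for $-T/4\le t\le-S$, with $S$ finite and independent of $L$. Suppose that it fails for infinitely many $L$, and translate the first failure to time zero. A limit of the translates solves (4) on $[-1,0]$ with force at most zero. It lies below $\tilde u$ and touches it at time zero. This contradicts Lemma 5.

Let $\underline u_\delta$ be the pointwise infimum of all pinned states at force $\delta$. We have shown that
$$\underline u_0\le u^\circ\le\underline u_\delta .$$
We now use the statistical tilt symmetry of the LIM [4]. The law of $\Xi$ is invariant under a constant shift of $v$, so $\underline u_\delta$ has the law of $\underline u_0+\delta/m^2$. Therefore
$$0\le\big\langle\arctan\underline u_\delta(x)-\arctan\underline u_0(x)\big\rangle\le\delta/m^2 .\tag{16}$$
Let $\delta\to0$ along a sequence. Almost surely, every limit point $u^\circ$ agrees with $\underline u_0$ at all rational $x$. By continuity it is unique and lies below every pinned state at force zero. Thus $u^*_0$ exists and $u_L(t_*)\to u^*_0$. The symmetry gives $u^*_w$ for each $w$.

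Limit points of $u_L(t_*+\cdot)$ are solutions that start from $u^*_0$ with force $f$, which proves existence. By (15) and Lemma 5, $u^*_0<u^*_\delta$. Lemma 5, applied at a first contact, then shows that every such solution stays below every solution that starts from $u^*_\delta$ with force $f+\delta$.

The second family has the law of the first, shifted by $\delta/m^2$. Applying (16) to their pointwise infima at rational $(x,t)$ proves uniqueness. This gives (i), and $u_L(t_*+\cdot)\to u$.

The limits (5) follow from
$$2q*[H(t_*+t)-H(t_*)]=W(t_*+t)-W(t_*)+O(\varepsilon^2)$$
and $z(t_*)=\frac12-\tilde\eta(u_L(t_*))$.

If $f=w$ for large $t$, then $f_L\le w$ throughout, and the pile almost surely comes to rest. The proof of (15) now applies at all times to pinned states at force $w+\delta$. So every limit of the final state is pinned at force $w$ and lies below every $\underline u_{w+\delta}$. By (16) it equals $u^*_w$. This proves (ii).

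The well automaton satisfies (11) exactly, with $u_L=W=Y$ and $E=0$. Take $T=2/\mu$ and start at time $-T/2$ from the constant $Y=-T/2-1/(2\mu)$, with force $m^2(t\wedge0)$.

Since $\eta\ge-\frac12$, this constant lies below every fixed point at zero force, and the first step does not lower it. The map $h\mapsto h+\eta(x,h)$ is non-decreasing. Hence the iterates increase and stay below every such fixed point. They are bounded by (13), and the wells are discrete. So they reach the least fixed point at a finite time $t_*\ge0$. The rest of the proof applies unchanged and gives (iii). ∎

*Proof of Theorem 2.* The fields $Y$, $y$ and $e$ are now constant on cells, and $q$ acts on cell averages as $1+\nu\varepsilon^2\nabla^2$. Replace $\|\cdot\|_\alpha$ by the maximum norm, and $\|g\|_*$ by the maximum of $|g(I)|$ over cells $I$. The five lemmas carry over as follows.

- Lemma 1, for constant $v$ and $I=\mathbb T$, gives the growth bound and the Ornstein–Uhlenbeck limit in each cell. Different cells have independent columns.
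- The Dirichlet Laplacian has a spectral gap. So (8) becomes $\|q_k*g\|_\infty\le C\varepsilon^2e^{-cs}\|g\|_*$, and (9) holds with $s$ in place of $s^{\alpha/2}$.
- In Lemma 3 at most $CLA$ grains are emitted, and each adds variance $O(\varepsilon^2)$ to a cell sum of $\tau$. The bounds improve to $C\varepsilon\sqrt A\log L$ for $\tau$ and $C\varepsilon^2\sqrt A\log L$ for $e$.
- Lemma 4 holds with $|\Lambda|L$ sites, because the jump matrix is symmetric and substochastic with spectral radius below one.
- Lemma 5 follows from the continuity of $\xi_x$. Just before a contact at $x$ we would have $\dot\Delta_x\ge\delta-o(1)$, which is incompatible with $\Delta\ge0$.

Finally, let $\phi=(-\nu\nabla^2)^{-1}1$, which is positive on $\Lambda$. Use the ramp $\Phi=\varepsilon^2(T_0+t\wedge0)$ with $T_0=2\varepsilon^{-2}\log L$. Replace the reference heights $T_0$, $t\wedge0$ and $\delta/m^2$ by $T_0\phi$, $(t\wedge0)\phi$ and $\delta\phi$. The shift by $\delta\phi$ preserves the law of the independent $\xi_x$. The proof of Theorem 1 now applies, with changes only in the constants. ∎

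In conclusion, the Manna rules contain a short-range quenched medium, the parity field (2). In the limits studied here it supplies the whole pinning force. The redistribution noise reduces to a static tilt, and postponed topplings vanish by (14). Stationary density fluctuations, toppling profiles and their time dependence therefore converge to those of the point-disorder LIM, with no fitted parameter.

The theorems concern responses to additions of order $\sqrt L$ grains. They do not resolve these into single-grain avalanches or give values for the critical exponents. The continuum limit in $d=2,3$ also remains open, since the chaining of Lemma 1 would require interfaces of regularity $\alpha>d$.
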